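# Absence of shocks and modified scattering for the fractional KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha\in(-1,1)\setminus\{0\}$, we prove that small, smooth, localized data for $u_t+uu_x=|D|^\alpha u_x$ generate global smooth solutions. These solutions decay at the sharp rate $t^{-1/2}$ and scatter with an explicit logarithmic phase correction. No condition is imposed on the mean of the data. This answers a question of Klein and Saut.

## 1. Introduction

We study real solutions of the fractional KdV equation
$$u_t+uu_x=|D|^\alpha u_x,\qquad u(0)=u_0,\qquad x\in\mathbb R,\quad D=-i\partial_x. \tag{1.1}$$
For $\alpha=0$ this is Burgers' equation in a moving frame, and every nonzero smooth localized solution forms a shock. The cases $\alpha=-\frac12$ and $\alpha=\frac12$ have the dispersion of deep-water gravity and capillary waves.

Klein and Saut [KS, §2.3] asked whether (1.1) has global small solutions when the dispersion is weak. Ehrnström and Wang [EW, §1.2] raised the question again for localized data and $0<\alpha<\frac12$, and pointed to the low frequencies as the obstacle.

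**Previous results.** To my knowledge, the best results for $-1<\alpha<1$, $\alpha\ne0$, are the following.

* Data of size $\epsilon$ in $H^3$ have lifespan at least $c\epsilon^{-2}$ (Ehrnström and Wang [EW], extending [HITW]).
* For $\alpha>\frac23$, smooth solutions of any size are global (Molinet, Pilod and Vento [MPV]). The proof uses the conservation laws and gives no decay.
* For $\alpha<0$, some smooth solutions form singularities [CCG, HT].
* If $uu_x$ is replaced by the cubic term $u^2u_x$, small localized solutions are global and have modified scattering (Saut and Wang [SW1, SW2]).

For $\alpha=1$ and $\alpha=2$, dispersive decay on long finite time intervals was proved in [IT1] and [IKT].

Put $\beta=1+\alpha$ and $N=100$. For $t>0$ and $x<0$, define the local frequency and the phase by
$$k(t,x)=\Big(\frac{|x|}{\beta t}\Big)^{1/\alpha},\qquad \phi(t,x)=-\alpha t k^{\beta}.$$

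**Theorem.** *Let $\alpha\in(-1,1)\setminus\{0\}$ and let $\delta>0$ be sufficiently small. There is $\epsilon_0>0$ such that the following holds whenever*
$$\epsilon:=\|u_0\|_{H^N}+\|xu_0\|_{H^1}\le\epsilon_0 .$$

*(a) Equation (1.1) has a unique global solution $u\in C(\mathbb R;H^N)$, and*
$$\|u(t)\|_{H^N}\lesssim\epsilon\langle t\rangle^{2\delta},\qquad \|u(t)\|_{W^{5,\infty}}\lesssim\epsilon\langle t\rangle^{-1/2}.$$

*(b) There is a bounded continuous function $V:(0,\infty)\to\mathbb C$ such that*
$$u(t,x)=\frac{2}{\sqrt t}\,\mathbf 1_{x<0}\,\mathrm{Re}\Big[V(k)\exp\big(i\phi+i\gamma_\alpha k^{1-\alpha}|V(k)|^2\log t\big)\Big]+\mathcal R(t,x),$$
*where $t^{1/2}\|\mathcal R(t)\|_\infty+\|\mathcal R(t)\|_2\to0$ as $t\to+\infty$, and*
$$\gamma_\alpha=\frac{\mathbf 1_{\alpha>0}}{1+\alpha}-\frac1{2(2^\alpha-1)}\ne0 .$$

Global existence is new for $-1<\alpha\le\frac23$, $\alpha\neq0$. The decay and the asymptotics are new in the whole range. Since $\|u\|_2$ is conserved, $V\not\equiv0$ unless $u_0=0$, so the decay rate is sharp. The first term of $\gamma_\alpha$ comes from a mean flow generated by the wave, and the second from its second harmonic.

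**Method.** We use the scheme by which Guo, Han and Zhang [GHZ] excluded shocks for the one-dimensional Euler–Poisson system. One performs normal forms at the level of the energy (see also [AD, HITW]), both for the solution and for its derivative along a homogeneous vector field. The equation then converts the vector field bound into the weighted bound needed for decay.

For (1.1) the vector field is the generator of scaling. As in [IT1, IKT], we estimate it in a version of $\dot H^{-1/2}$. In contrast with [GHZ], the normal form is singular at frequency zero. Two further ideas deal with this.

1. In the region where waves of frequency $\lambda$ travel, $u$ is a narrow-band wave plus a remainder whose Lipschitz norm is small in $L^1_t$ on dyadic time intervals. There, two normal forms, ordered by the sizes of their low frequencies, close the estimate without logarithmic loss (§5).
2. Sharp decay follows from the almost conservation of $\int u^2$ in thin cones, which needs no normal form (§6).

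We also use short-time Strichartz estimates as in [KT], and testing by wave packets as in [IT2].

## 2. Setup

### Notation

Let $\omega(\xi)=\xi|\xi|^\alpha$ and $\mathcal L=\partial_t-i\omega(D)$, so that $\mathcal Lu=-\frac12(u^2)_x$. We have
$$\omega'(k)=-x/t,\qquad\phi_x=k,\qquad\phi_t=\omega(k).$$
We write $(f,g)=\int fg\,dx$, without conjugation. The operator $i\omega(D)$ is antisymmetric for this pairing. The positive-frequency part of $f$ is $f_+$.

Fix
$$\tfrac12<\theta<\min(1,1/\beta),\qquad s=|\alpha|\beta/200 .$$
We then choose $\sigma$, $\delta$ and $\epsilon_0$ sufficiently small, in this order. Implicit constants may depend on $\alpha,\sigma,\delta$. Constants $C$ in exponents are absolute.

Frequencies in sums range over $2^{\mathbb Z/100}$. We use the following smooth even cutoffs.

* $\varphi=1$ on $[-1,1]$ and $\varphi$ is supported in $|\xi|\le2^{1/100}$. Set $f_{\le\lambda}=P_{\le\lambda}f=\varphi(D/\lambda)f$.
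* $\psi(\xi)=\varphi(\xi)-\varphi(2^{1/100}\xi)$, which is supported in $||\xi|-1|\le0.01$. Set $f_\lambda=\psi(D/\lambda)f$.
* $\Psi=1$ for $||\xi|-1|\le0.09$ and $\Psi$ is supported in $||\xi|-1|\le0.1$. Set $\Psi_+=\mathbf 1_{\xi>0}\Psi$.
* $\tilde P_\lambda$ has symbol $1$ on $0.8\le|\xi|/\lambda\le1.2$, supported in $0.5\le|\xi|/\lambda\le2$.

A *bump of size $A$ at frequency $\nu$* is a symbol $m$ supported in $|\xi|\sim\nu$ with $|m^{(j)}|\lesssim_jA\nu^{-j}$. Its kernel is $O(A\nu\langle\nu y\rangle^{-M})$ for every $M$.

The resonance function is $\Phi(\eta,\xi)=\omega(\eta)+\omega(\xi)-\omega(\eta+\xi)$. For $|\eta|\sim|\eta+\xi|\sim\lambda$ and $\xi\neq0$,
$$|\partial_\eta^i\partial_\xi^j(1/\Phi)|\lesssim\lambda^{-i}|\xi|^{-1-j}(\lambda^\alpha+|\xi|^\alpha)^{-1}. \tag{2.1}$$
To see this, scale to $\lambda=1$. For small $\xi$, use $\Phi/\xi=|\xi|^\alpha-\int_0^1\omega'(\eta+\tau\xi)\,d\tau$. For $|\xi|\sim1$, use compactness and the fact that $(y+z)^\beta\ne y^\beta+z^\beta$ for $y,z>0$.

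### Norms

For $T\ge1$ define
$$\|f\|_{\mathcal B}=\sum_\lambda\langle\lambda\rangle^5\|f_\lambda\|_\infty,\qquad \|f\|_{Y_T}^2=\frac1{2\pi}\int\frac{\min(1,T|\xi|)^{2\delta}}{|\xi|}\,|\hat f|^2\,d\xi .$$
For $t\ge T$ we have $\|f\|_{Y_T}\le\|f\|_{Y_t}\le(t/T)^\delta\|f\|_{Y_T}$. The weight in $Y_T$ is at least $1/\max(|\xi|,1/T)$. Hence
$$\|v_{\le\nu}\|_2\lesssim(\nu+1/T)^{1/2}\|v\|_{Y_T},\qquad \sum_{\mu\ge1/T}\mu^{-1}\|v_{\le2\mu}\|_2^2\lesssim\|v\|_{Y_T}^2. \tag{2.2}$$
Frequency supports then give
$$\|P_{\le\nu}(uv)\|_2\lesssim\langle\nu\rangle^{1/2}\|u\|_{\mathcal B}\|v\|_{Y_T}, \tag{2.3}$$
and, if $f$ has spectrum in $|\xi|\lesssim\lambda$,
$$|(f,v_+^2)|\lesssim(\lambda+1/T)\|f\|_\infty\|v\|_{Y_T}^2. \tag{2.4}$$

### The vector field

We use the classical local theory [ABFS]. Equation (1.1) has a unique maximal solution in $C_tH^N$. It conserves $\|u\|_2$ and continues as long as its $H^N$ norm stays bounded. For small data it satisfies $\|u\|_{H^N}\lesssim\epsilon$ on $[0,2]$. By the symmetry $(t,x)\to(-t,-x)$, we consider only $t\ge0$.

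Set $Su=xu_x+\beta tu_t+\alpha u$. The functions $u^\tau=e^{\alpha\tau}u(e^{\beta\tau}t,e^\tau x)$ solve (1.1). Since $xu_0'\in L^2$, the standard $L^2$ estimate for differences gives $\|u^\tau-u\|_2=O(\tau)$ locally in time. Thus $Su\in L^\infty_{\rm loc}L^2$, and both $v=u$ and $v=Su$ satisfy
$$\mathcal Lv=-\iota\,(uv)_x,\qquad\iota=\tfrac12\ \text{ for }v=u,\quad\iota=1\ \text{ for }v=Su. \tag{2.5}$$
The equation also gives
$$(xu)_x+i\beta t\,\omega(D)u-\tfrac{\beta t}2(u^2)_x=Su+(1-\alpha)u. \tag{2.6}$$

Differentiating the $Y_T$ norm, first with a frequency truncation which is then removed, gives
$$\frac d{dt}\|v\|_{Y_T}^2=2\iota\big(uv,\;i\,\mathrm{sgn}(D)\min(1,T|D|)^{2\delta}v\big).$$
The symbol differs from $i\,\mathrm{sgn}\,\xi$ only for $|\xi|\le1/T$. By (2.2), (2.3) and the reality of $u$ and $v$,
$$\frac d{dt}\|v\|_{Y_T}^2=-4\iota\,\mathrm{Im}\,(u,v_+^2)+O\big(T^{-1/2}\|u\|_{\mathcal B}\|v\|_{Y_T}^2\big). \tag{2.7}$$
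We have $\|\hat u_0\|_\infty\lesssim\epsilon$ and $Su(0)=(xu_0)'+(\alpha-1)u_0$, so $\|v(0)\|_{Y_1}\lesssim\epsilon$. These norms are therefore finite and continuous in time. By (2.4) and (2.7), $\|v\|_{Y_1}\lesssim\epsilon$ on $[0,2]$.

### The bootstrap

Let $\mathcal E(t)=\|u\|_{H^N}+\|u\|_{Y_t}+\|Su\|_{Y_t}$. Assume that on $[1,T^*]$
$$t^{1/2}\|u\|_{\mathcal B}+t^{-2\delta}\mathcal E(t)\le\epsilon_1:=\epsilon^{2/3}. \tag{2.8}$$
Part (a) follows by continuity once we improve the right side to $C\epsilon$. Put
$$\epsilon_2=\epsilon+\sup_{[1,T^*]}t^{-2\delta}\mathcal E(t)\le2\epsilon_1.$$
Throughout, $T\in[1,T^*]$ and $t\in J=[T,2T]\cap[1,T^*]$.

## 3. The high Sobolev norm

**Proposition 1.** $\|u(t)\|_{H^N}\lesssim\epsilon t^{\delta}$.

*Proof.* Let $\Lambda[m]$ denote the trilinear form with symbol $m$ on $\xi_1+\xi_2+\xi_3=0$, evaluated at $(u,u,u)$. Then
$$\frac d{dt}\|\partial_x^Nu\|_2^2=\Lambda[iq],$$
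where $q$ is a constant multiple of $\sum_j\xi_j^{2N+1}$. This polynomial vanishes when any $\xi_j=0$.

By symmetry and a smooth partition of unity, we may replace $q$ by $\sum_{\mu\lesssim\lambda}q_{\lambda\mu}$. Here $q_{\lambda\mu}$ is supported in $|\xi_1|\sim|\xi_2|\sim\lambda$, $|\xi_3|\sim\mu$, and is a bump of size $\lambda^{2N}\mu$ in the variables $(\xi_1,\xi_3)$. By (2.1), $m=m_{\lambda\mu}=q_{\lambda\mu}/\Phi(\xi_1,\xi_3)$ is a bump of size
$$\langle\mu\rangle s_\lambda,\qquad s_\lambda=\lambda\langle\lambda\rangle^{2N-1}.$$

Let $b=u_{\le c\lambda}$ with $c$ small, and $\tilde u=u-b$. Then $\sum_\lambda s_\lambda\|\tilde u\|_2^2\lesssim\|u\|_{H^N}^2$. Hence the correction $\mathcal C=\sum\Lambda[m_{\lambda\mu}]$ is $O(\|u\|_{\mathcal B}\|u\|^2_{H^N})$.

The derivative of $\|\partial_x^Nu\|_2^2-\mathcal C$ consists of the quartic terms obtained by putting $\frac12(u^2)_x$ in one slot. The third slot is controlled by
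$$\sum_\mu\mu\langle\mu\rangle\|\tilde P_\mu(u^2)\|_\infty\lesssim\|u\|_{\mathcal B}^2.$$
In the first two slots we may replace $u^2/2$ by $bu+\tilde u^2/2$, and $\|(\tilde u^2)_x\|_2\lesssim\|u\|_{\mathcal B}\|\tilde u\|_2$. If $\eta$ is the frequency of $b$, the two terms containing $bu$ have, up to a constant, the combined symbol
$$(\xi_1+\eta)m(\xi_1+\eta,\xi_3)-(\xi_1+\xi_3)m(\xi_1,\xi_3)=\eta\int_0^1[\partial_1(\xi_1m)](\xi_1+\tau\eta,\xi_3)\,d\tau-\xi_3m(\xi_1,\xi_3).$$
So the derivative falls on $b$ or on the third factor. After summation in $\mu$, these terms are $O(s_\lambda\|\tilde u\|_2^2\|u\|_{\mathcal B}^2)$. Therefore
$$\Big|\frac d{dt}\big(\|u\|_2^2+\|\partial_x^Nu\|_2^2-\mathrm{Re}\,\mathcal C\big)\Big|\lesssim\epsilon_1^2t^{-1}\|u\|_{H^N}^2.$$
Gronwall's inequality finishes the proof. ∎

## 4. Estimates away from the local frequency

**Lemma 2.** *Fix $(t,x)$ and $\nu>0$. Let $m$ be a bump of size $1$ supported in $0.9\nu\le|\xi|\le1.1\nu$. If $x<0$, assume that $m(\pm k)=0$. Then $r=m/(x+t\omega')$ is a bump of size $(|x|+t\nu^\alpha)^{-1}$. With $K_\nu(y)=\nu\langle\nu y\rangle^{-2}$, we have*
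$$m(D)u(x)=\frac{\beta t}2\,r(D)(u^2)(x)+O\Big(\frac{K_\nu*(|\tilde P_\nu u|+|\tilde P_\nu Su|)(x)}{\nu\,(|x|+t\nu^\alpha)}\Big).$$

*Proof.* If $x<0$ and $k\in[\nu/2,2\nu]$, then $x+t\omega'(\xi)=\beta t(|\xi|^\alpha-k^\alpha)$. Its zeros are simple and $m$ cancels them. Otherwise $|x+t\omega'|\sim|x|+t\nu^\alpha$ on the support of $m$. This gives the bound for $r$.

Now apply $r(D)\partial^{-1}$ to (2.6), use $r(D)(yu)=y\,r(D)u-ir'(D)u$, and evaluate at $y=x$. ∎

Define
$$F_\nu=\nu^{-1}\big(\|\tilde P_\nu u\|_\infty+\|\tilde P_\nu Su\|_\infty\big)+t\|\tilde P_\nu(u^2)\|_\infty,\qquad E_\nu=\min\Big(\frac{F_\nu}{t\nu^\alpha},\|\tilde P_\nu u\|_\infty\Big).$$
For $m$ as in Lemma 2, that lemma and Bernstein's inequality give
$$|m(D)u(x)|\lesssim\min\Big(E_\nu,\frac{F_\nu}{|x|+t\nu^\alpha}\Big),\qquad F_\nu\lesssim\epsilon_2T^{5\delta}\quad\text{for }\nu\ge T^{-4}. \tag{4.1}$$

Sum (4.1) over $T^{-4}\le\nu\le T$, and use the $L^2$ and $H^N$ bounds for the other frequencies. For $-CT^2\le x<0$ we obtain
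$$|m(D)u(x)|\lesssim\frac{\epsilon_2T^{6\delta}}{|x|}\qquad\text{if }\ |\xi^jm^{(j)}|\lesssim_j1\ \text{ and }\ m(\pm k)=0. \tag{4.2}$$

After integration in time, the loss $T^{C\delta}$ disappears from the Lipschitz norm.

**Lemma 3.** *The function $\rho=\sum_\nu\nu E_\nu$ satisfies $\int_J\rho\,dt\lesssim\epsilon_1$.*

*Proof.* For $\nu<T^{-4}$ and $\nu>T^{1/40}$, use $E_\nu\le\|\tilde P_\nu u\|_\infty$ and the $H^N$ bound. By (4.1), the range $T^{-4}\le\nu\le T^{-1/40}$ contributes $O(\epsilon_1T^{5\delta-(1-\alpha)/40})$. The term $u^2$ in $F_\nu$ is acceptable because
$$\sum_\nu\nu^{1-\alpha}\|\tilde P_\nu(u^2)\|_\infty\lesssim\epsilon_1^2/T.$$

Let $T^{-1/40}\le\nu\le T^{1/40}$. Van der Corput's lemma and the $TT^*$ argument give the Strichartz estimate
$$\|e^{it\omega(D)}\tilde P_\nu f\|_{L^4_tL^\infty_x}\lesssim\nu^{(1-\alpha)/4}\|\tilde P_\nu f\|_2.$$
Apply it to (2.5) on a subinterval of $J$ of length at most $T^{1/2}$. By (2.2) and (2.3),
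$$\|\tilde P_\nu v\|_{L^4L^\infty}\lesssim\epsilon_1T^{2\delta}\nu^{1/2}\langle\nu\rangle^{3/2},\qquad v\in\{u,Su\}.$$
Hölder's inequality and summation over $O(T^{1/2})$ subintervals give
$$\int_J\|\tilde P_\nu v\|_\infty\,dt\lesssim\epsilon_1T^{7/8+2\delta}\nu^{1/2}\langle\nu\rangle^{3/2}.$$
Multiplying by $\nu^{-\alpha}/T$ and summing in $\nu$, we get $O(\epsilon_1T^{3/40-1/8+2\delta})=O(\epsilon_1)$. ∎

**Zones.** Call $\lambda>0$ *admissible* if $T^{-\theta}\lesssim\lambda\lesssim T^{1/40}$, and put $X=T\lambda^\alpha$. By the choice of $\theta$, there is $c=c(\alpha)>0$ such that
$$T^{1/2+c}\lesssim X\lesssim T^2,\qquad\lambda X\gtrsim T^c. \tag{4.3}$$
For $1\le j\le9$ let
$$I_j=I_j(t,\lambda)=\{x<0:\ |k/\lambda-1|\le j/100\}.$$
These are nested intervals in $|x|\sim X$, separated from one another's endpoints by distances $\sim X$. A kernel at frequency $\lambda$ therefore gains an arbitrary power of $T^{-1}$ between $I_j$ and the complement of $I_{j+1}$. Terms with such a gain are called *negligible*.

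## 5. The energy estimate in $Y_T$

**Proposition 4.** *For $v\in\{u,Su\}$, we have $\sup_J\|v\|_{Y_T}\le(1+C\epsilon_1)\|v(T)\|_{Y_T}$.*

*Proof.* Each occurrence of $v$ in an estimate contributes a factor $\sup_J\|v\|_{Y_T}$, which we omit. By (2.7), it suffices to show that the integral of $(u,v_+^2)$ over any subinterval of $J$ is $O(\epsilon_1)$.

By (2.4) and Bernstein's inequality, the frequencies $\lambda<T^{-\theta}$ and $\lambda>T^{1/40}$ of $u$ contribute $O(\epsilon_1/T)$ at each time. Here we use $\theta>\frac12$.

Fix an admissible $\lambda$. Let $\chi$ and $\chi'$ be smooth functions of $k/\lambda$, with $\chi=1$ on $I_3$ and supported in $I_4$, and $\chi'=1$ on $I_6$ and supported in $I_7$. (In this section, primes on $\chi,\zeta,G,Q,Z,R$ are labels.) Define
$$b=u_{\le\lambda/100},\quad U=\Psi(D/\lambda)u,\quad e=u-b-U,\quad G=\tilde P_\lambda(\chi u_\lambda),\quad G'=\tilde P_\lambda(\chi'U).$$
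By (4.1), $\|u_\lambda-G\|_\infty\lesssim E_\lambda$. By (2.4) and Lemma 3, replacing every $u_\lambda$ by the corresponding $G$ costs $O(\epsilon_1)$ in total.

Set
$$A=\epsilon_1T^{-1/2}\langle\lambda\rangle^{-5},\qquad p=\min(1,\lambda^\alpha),\qquad\Theta=A(T/p)^{1/2}.$$
We will prove
$$\Big|\int(G,v_+^2)\,dt\Big|\lesssim\langle\lambda\rangle\big(\lambda^{1/2}\Theta+\lambda\Theta^2\big). \tag{5.1}$$
Since $\lambda^{1/2}\Theta=\epsilon_1\langle\lambda\rangle^{-5}\max(\lambda,\lambda^{1-\alpha})^{1/2}$ and $|\alpha|<1$, the right side sums over $\lambda$ to $O(\epsilon_1)$.

**Step 1: the equation for $G$ and $G'$.** Let $\mathcal P=\mathcal L+b\,\partial_x$ and $\rho_1=\rho+1/T$, so that $\int_J\rho_1\,dt\lesssim1$. Let $W=\langle x/X\rangle$. We claim that
$$\|WG\|_\infty\lesssim A,\qquad\|\mathcal PG\|_\infty\lesssim A\rho_1, \tag{5.2}$$
and likewise for $G'$. The first bound is immediate from (2.8).

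By (2.8), $\|U\|_\infty+\|e\|_\infty\lesssim A$. On $I_9$ the symbols defining $b$ and $e$ vanish at $\pm k$, so (4.1) gives
$$|e_\nu|\lesssim E_\nu,\qquad|b_x|+\lambda|e|\lesssim\rho\qquad\text{on }I_9. \tag{5.3}$$
Let $\Pi$ be $\psi(D/\lambda)$ or $\Psi(D/\lambda)$, and let $f=\Pi u$. We have
$$u^2/2=bu-b^2/2+U^2/2+e(U+e/2),$$
and $\Pi$ annihilates $b^2$ and $U^2$. Thus
$$\mathcal Pf=-[\Pi\partial_x,b]\tilde P_\lambda u-\Pi\partial_x\big(e(U+e/2)\big).$$
By (5.3), this is $O(A\rho_1)$ on $I_7$. Next,
$$\mathcal P\tilde P_\lambda(\chi f)=\tilde P_\lambda\big(\chi\mathcal Pf+(\chi_t+b\chi_x)f-i[\omega(D),\chi]f\big)+[b,\tilde P_\lambda]\partial_x(\chi f).$$
By (4.3), $|\chi_t+b\chi_x|\lesssim1/T$. In the first commutator, $\omega$ may be cut off to $|\xi|\sim\lambda$, so that term is $O(A\lambda^\alpha/X)=O(A/T)$. The last term is $O(A\rho_1)$ by (5.3). The same holds with $\chi'$ in place of $\chi$. This proves (5.2).

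**Step 2: a normal form operator.** Let $\zeta$ be a bump of size $1$ at frequency $\lambda$. Let $B(G,f)$ be the bilinear operator with symbol $\zeta(\eta+\xi)/(i\Phi(\eta,\xi))$, where $\eta$ is the frequency of $G$. We insert in the symbol a smooth cutoff to $|\eta|\sim\lambda$ which equals $1$ for $\lambda/4\le|\eta|\le4\lambda$.

Fourier inversion in $\eta$ and (2.1) give
$$B(G,f)(x)=\int G(x-y)\,[n_y(D)f](x)\,dy,\qquad|\xi n_y|+|\xi^2\partial_\xi n_y|\lesssim p^{-1}\lambda\langle\lambda y\rangle^{-M}, \tag{5.4}$$
with $n_y$ supported in $|\xi|\lesssim\lambda$. In particular,
$$\|B(G,f)\|_2\lesssim p^{-1}\|G\|_\infty\,\big\||D|^{-1}f_{\le C\lambda}\big\|_2. \tag{5.5}$$

Let $\mu_0$ be the least frequency that is at least $1/(pT)$. Then $Ap^{-1}\mu_0^{-1/2}\sim\Theta$. Let $f=q(D)v$, where $|q|+|\xi\partial_\xi q|\lesssim1$ and $q$ is supported in $|\xi|\gtrsim\mu_0$. We claim that
$$\mathcal PB(G,f)=\zeta(D)(Gf)+R,\qquad\int_J\|R\|_2\,dt\lesssim\langle\lambda\rangle\Theta, \tag{5.6}$$
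and likewise for $G'$. The definition of $B$ gives
$$R=B(\mathcal PG,f)+\big[bB(G_x,f)-B(bG_x,f)\big]+bB(G,f_x)+B(G,\mathcal Lf).$$

Since $\||D|^{-1}f\|_2\lesssim\mu_0^{-1/2}$, the first term is $O(\rho_1\Theta)$ in $L^2$. The second obeys the same bound. Indeed, in (5.4) it carries the factor $(b(x)-b(x-y))G_x(x-y)$, which is $O(\rho|y|\lambda A)$ up to negligible terms. The third term is $O(T^{-1/2}Ap^{-1}\lambda^{1/2})$, whose time integral is $O(\langle\lambda\rangle\Theta)$.

For the fourth term, note that a multiplier with $|m|+X^{-1}|\partial_\xi m|\lesssim1$ is bounded on $L^2(W^{\pm2}dx)$, by the Leibniz rule and duality. This applies to $\xi n_yq$, because $1/\mu_0\le X$. Hence (2.5), (5.2) and (5.4) give
$$\|B(G,\mathcal Lf)\|_2\lesssim Ap^{-1}\|W^{-1}P_{\le C\lambda}(uv)\|_2.$$
It remains to show that
$$\int_J\|W^{-1}P_{\le C\lambda}(uv)\|_2\,dt\lesssim\langle\lambda\rangle(pT)^{1/2}. \tag{5.7}$$
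If $\alpha<0$ or $\lambda\ge1$, then $p\ge\langle\lambda\rangle^{-1}$, and (5.7) follows from (2.3).

Suppose that $\alpha>0$ and $\lambda<1$, so that $p=\lambda^\alpha$. The frequencies $\nu\lesssim\lambda$ of $u$ contribute $O((\lambda/T)^{1/2})$ to the integrand, which is acceptable. For $\nu\gg\lambda$ we have $W\sim(\nu/\lambda)^\alpha$ on $I_1(t,\nu)$, and $|u_\nu|\lesssim E_\nu$ elsewhere. These frequencies contribute at most a constant times
$$\sum_{\nu\gg\lambda}\nu^{1/2}\big((\lambda/\nu)^{\alpha/2}\|u_\nu\|_\infty+E_\nu\big)\lesssim(p/T)^{1/2}+\lambda^{-1/2}\rho.$$
Since $\lambda pT=\lambda X\gtrsim1$, this proves (5.7), and hence (5.6).

**Step 3: the first normal form.** Let $l=P_{\le\lambda/8}v_+$. Then $(G,l^2)=0$ and $v_+^2-l^2=(v_++l)(v_+-l)$. Hence
$$(G,v_+^2)=(Q,v),\qquad Q=\zeta(D)\big(G\,q_0(D)v\big),$$
where
$$q_0(\xi)=\mathbf 1_{\xi>0}\big(1+\varphi(8\xi/\lambda)\big),\qquad\zeta(-\xi)=\mathbf 1_{\xi>0}\big(\varphi(\xi/2\lambda)-\varphi(8\xi/\lambda)\big).$$
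Define $Q_\mu$, $Q_{<\mu}$ and $Q_{\ge\mu}$ by replacing $v$ in $Q$ with $v_\mu$, $\sum_{\kappa<\mu}v_\kappa$ and $\sum_{\kappa\ge\mu}v_\kappa$. For $\mu\ge\mu_0$ let
$$Z_\mu=B(G,q_0(D)v_\mu),\qquad R_\mu=\mathcal PZ_\mu-Q_\mu,$$
and define $Z_{\ge\mu}$ and $R_{\ge\mu}$ in the same way.

Put $c_\mu=\mu^{-1/2}\|v_{\le2\mu}\|_2$. By (2.2), $\sum_{\mu\ge\mu_0}c_\mu^2\lesssim1$. Step 2 gives
$$\begin{aligned}\|Q_\mu\|_2+\|Q_{<\mu}\|_2&\lesssim A\mu^{1/2}c_\mu,\\ \|Z_\mu\|_2+\|Z_{\ge\mu}\|_2&\lesssim Ap^{-1}\sum_{\kappa\ge\mu}\kappa^{-1/2}c_\kappa\lesssim\Theta(\mu_0/\mu)^{1/2},\\ \int_J\big(\|R_\mu\|_2+\|R_{\ge\mu}\|_2\big)\,dt&\lesssim\langle\lambda\rangle\Theta.\end{aligned} \tag{5.8}$$
All these functions have spectrum in $|\xi|\lesssim\lambda$.

The time integral of $(Q_{<\mu_0},v)$ is $O(TA\mu_0^{1/2}\lambda^{1/2})=O(\lambda^{1/2}\Theta)$. For the rest of $Q$, put $Z=Z_{\ge\mu_0}$. By (2.5),
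$$\frac d{dt}(Z,v)=(Q_{\ge\mu_0}+R_{\ge\mu_0},v)+(Z_x,\iota uv-bv).$$
By (5.8), the boundary terms and the term $R_{\ge\mu_0}$ obey the bound (5.1).

The last pairing equals $(Z_x,(U+e)\,q_1(D)v)$. Here $q_1=1$ if $v=Su$. If $v=u$, then $q_1=\frac12(1-\varphi(100\xi/\lambda))$, because $u^2/2-bu=(u-b)^2/2-b^2/2$ and $(Z_x,b^2)=0$.

By (5.4), $Z_x$ is negligible outside $I_5$. On $I_5$, the difference $U-G'$ is negligible. By (5.3), the term with $e$ is bounded by
$$\lambda\Theta\sum_{\nu\gtrsim\lambda}\nu^{1/2}E_\nu\lesssim\lambda^{1/2}\Theta\rho,$$
up to a negligible error. We are left with
$$(Z_x,Q'),\qquad Q'=\zeta'(D)\big(G'q_1(D)v\big),$$
where $\zeta'$ is a bump equal to $1$ on $-\mathrm{supp}\,\zeta$.

**Step 4: the second normal form.** Define the primed versions of the functions in (5.8), using $G',\zeta',q_1$. They obey the same bounds. For any two functions $f,g$ we have the exact identity
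$$\frac d{dt}(f_x,g)=(f_x,\mathcal Pg)-(\mathcal Pf,g_x),$$
since the terms containing $b$ cancel. Apply it to $f=Z_\mu$ and $g=Z'_{\ge\mu}$. This gives
$$\begin{aligned}(Z_x,Q')=\sum_{\mu\ge\mu_0}\Big[&\frac d{dt}(\partial_xZ_\mu,Z'_{\ge\mu})+(R_\mu,\partial_xZ'_{\ge\mu})-(\partial_xZ_\mu,R'_{\ge\mu})\\&+(\partial_xZ_\mu,Q'_{<\mu})+(Q_\mu,\partial_xZ'_{\ge\mu})\Big].\end{aligned}$$
By (5.8), the time integral of the first line is bounded by
$$\langle\lambda\rangle\lambda\Theta^2\sum_{\mu\ge\mu_0}(\mu_0/\mu)^{1/2}\lesssim\langle\lambda\rangle\lambda\Theta^2.$$
By Schur's test, the second line is bounded at each time by
$$\lambda A^2p^{-1}\sum_{\kappa\ge\mu\ge\mu_0}(\mu/\kappa)^{1/2}c_\mu c_\kappa\lesssim\lambda\Theta^2/T.$$
This proves (5.1) and the proposition. ∎

On each dyadic time interval, $\|v(t)\|_{Y_t}$ therefore grows by a factor at most $2^\delta(1+C\epsilon_1)\le2^{2\delta}$. Together with Proposition 1, this gives
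$$\mathcal E(t)\lesssim\epsilon t^{2\delta}. \tag{5.9}$$
From now on, (4.1) and (4.2) hold with $\epsilon$ in place of $\epsilon_2$.

## 6. Sharp decay

### Mass is transported along rays

Call a smooth real weight $a(t,x)$ *slow* at time $t\sim T$ if it is supported in $T^{-s}\le-x/t\le T^s$ and satisfies $|\partial_x^ja|\lesssim_jT^{s+j(s-1)}$.

**Lemma 5.** *If $a$ is slow and $T$ is large, then*
$$\frac d{dt}\int au^2\,dx=\int\Big(a_t+\frac xta_x\Big)u^2\,dx+O(\epsilon^2T^{-1-\beta/20}).$$

*Proof.* The derivative equals
$$\int a_tu^2+2(au,i\omega(D)u)+\tfrac23\int a_xu^3.$$
The cubic term is $O(\epsilon^2T^{-3/2+2s})$.

Let $\nu=T^{-1/10}$. Split $\omega=\omega_0+\omega_1+\omega_2$, where $\omega_0=\omega\,\varphi(\xi/\nu)$ and $\omega_2=\omega\,(1-\varphi(\nu\xi))$. The $H^N$ bound disposes of $\omega_2$.

In $(au,i\omega_0(D)u)$ we may replace the first $u$ by $u_{\le4\nu}$, because $\hat a$ is negligible for $|\xi|\ge\nu$. On the support of $a$ we have $\nu\ll k\ll1/\nu$, so (4.2) gives
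$$|u_{\le4\nu}|+\nu^{-\beta}|\omega_0(D)u|\lesssim\epsilon T^{-1+s+6\delta}.$$
Since $\|a\|_1\lesssim T^{1+2s}$, this term is $O(\epsilon^2T^{-1+4s+12\delta-\beta/10})$, which is acceptable.

Let $K$ be the kernel of $i\omega_1(D)$. It is real and odd, and $\|y^2K\|_1\lesssim\nu^{-2}$. Taylor's formula gives
$$\begin{aligned}2(au,K*u)&=\iint K(y)\big(a(x)-a(x-y)\big)u(x)u(x-y)\,dx\,dy\\&=-(a_xu,\omega_1'(D)u)+O(\epsilon^2\nu^{-2}T^{-2+3s}).\end{aligned}$$
The symbol $x/t+\omega_1'(\xi)$ vanishes at $\pm k$. By (4.2), on the support of $a$,
$$-\omega_1'(D)u=\frac xt\,u+O(\epsilon\nu^{-1}T^{-1+s+6\delta}).$$
Since $\|a_xu\|_1\lesssim\epsilon T^{-1/2+3s}$, the resulting error is acceptable. ∎

### The amplitude

For $\ell>0$ put
$$x_\ell=-\beta t\ell^\alpha,\qquad g=\Psi_+(D/\ell)u,\qquad U=2\,\mathrm{Re}\,g,\qquad\Gamma(t,\ell)=t^{1/2}(e^{-i\phi}g)(t,x_\ell).$$
Let $w(\ell)=\min(\ell^{(1-\alpha)/4},\ell^{-6})$.

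**Proposition 6.** *If $\ell$ is admissible, then $|\Gamma(t,\ell)|\lesssim\epsilon\,w(\ell)$.*

*Proof.* We use the zones $I_j(t,\ell)$ and $X=T\ell^\alpha$. By (4.2),
$$|u-U|\lesssim\epsilon T^{6\delta}/X\qquad\text{on }I_9. \tag{6.1}$$
With (2.2) and (4.3), this gives $\|u+U\|_{L^2(I_9)}\lesssim\epsilon T^{6\delta}\ell^{1/2}$.

For $x\in I_8$, apply Lemma 2 to $m=(\xi-k)\Psi_+(\xi/\ell)$, which is a bump of size $\ell$. Since $r(D)(U^2)=0$, we may replace $u^2$ by $(u-U)(u+U)$. Taking $L^2$ norms, we get
$$\|\partial_x(e^{-i\phi}g)\|_{L^2(I_8)}\lesssim\frac{\epsilon T^{2\delta}\ell^{1/2}}X+\frac{T\ell}X\cdot\frac{\epsilon^2T^{12\delta}\ell^{1/2}}X\lesssim\frac{\epsilon T^{12\delta}\ell^{1/2}\langle\ell\rangle^2}X. \tag{6.2}$$
We also have $\|g\|_2\lesssim\epsilon T^{2\delta}\min(\ell^{1/2},\ell^{-N})$. The inequality $\|f\|_\infty^2\lesssim X^{-1}\|f\|_2^2+\|f\|_2\|f_x\|_2$ on $I_8$ now yields
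$$|\Gamma(t,\ell)|\lesssim\epsilon T^{7\delta}w(\ell)^2. \tag{6.3}$$
Let $t_\ell=T_0\max(\ell,1/\ell)^{1/\sigma}$, where $T_0$ is a large constant. Since $\delta\ll\sigma$, (6.3) proves the proposition for $t\le t_\ell$.

Now let $T\ge t_\ell$, so that $T^{-\sigma}\le\ell\le T^\sigma$. Fix $0\le a_0\in C_c^\infty(-1,1)$ with $\int a_0=1$, and set
$$h=T^{-s/10},\qquad a(t,x)=h^{-1}a_0\Big(\frac{x-x_\ell}{th}\Big). \tag{6.4}$$
This weight is slow and is supported in $I_8$. It depends only on $x/t$, and $\int a\,dx=t$.

By (6.2) and Cauchy–Schwarz, $t^{1/2}e^{-i\phi}g=\Gamma+O(\epsilon h^{1/2}T^{C\sigma})$ on the support of $a$. For small $\sigma$, this and (6.1) show that on this support
$$t^{1/2}U\ \text{ and }\ t^{1/2}u\ \text{ both equal }\ \Gamma e^{i\phi}+\bar\Gamma e^{-i\phi}+O(\epsilon h^{1/3}). \tag{6.5}$$
By nonstationary phase, $\int ae^{in\phi}dx$ is negligible for integers $n\ne0$. Using (6.3), we obtain
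$$\int au^2\,dx=2|\Gamma|^2+O(\epsilon^2h^{1/4}). \tag{6.6}$$
Since $a_t+\frac xta_x=0$, Lemma 5 gives
$$\big||\Gamma(t,\ell)|^2-|\Gamma(T,\ell)|^2\big|\lesssim\epsilon^2T^{-s/40},\qquad t\in J. \tag{6.7}$$
Sum this over $T=2^jt_\ell$. For small $\sigma$ we have $t_\ell^{-s/40}\lesssim w(\ell)^2$, and the proposition follows. ∎

### Proof of part (a)

Let $\lambda$ be admissible. For $x\in I_1(t,\lambda)$, apply (4.1) to the symbol $\psi(\xi/\lambda)-\psi(k/\lambda)\Psi(\xi/k)$. For other $x$, apply it to $\psi(\xi/\lambda)$. We obtain
$$u_\lambda(t,x)=\frac2{\sqrt t}\,\mathbf 1_{x<0}\,\psi(k/\lambda)\,\mathrm{Re}\big(e^{i\phi}\Gamma(t,k)\big)+O\Big(\frac{\epsilon T^{5\delta}}{|x|+T\lambda^\alpha}\Big). \tag{6.8}$$
By Proposition 6, the main terms contribute $O(\epsilon t^{-1/2})$ to $\|u\|_{\mathcal B}$. By (4.3) and $\lambda\lesssim T^{1/40}$, the errors contribute $O(\epsilon t^{-1/2-c})$ for some $c>0$.

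By Bernstein's inequality and (5.9), the frequencies $\lambda<T^{-\theta}$ contribute $O(\epsilon T^{-\theta+2\delta})$, and the frequencies $\lambda>T^{1/40}$ contribute $O(\epsilon T^{-2})$. Thus
$$\|u\|_{\mathcal B}\lesssim\epsilon t^{-1/2}.$$
Together with (5.9), this improves (2.8) and proves part (a). ∎

## 7. Modified scattering

Let $\ell$ range over a compact subset of $(0,\infty)$, on which constants may now depend. Let $T$ be large, let $t\in[T,2T]$, and take $a$ and $h$ as in (6.4). We write $\approx$ for equality up to $O(T^{-c})$ for some $c>0$.

We need one standard expansion. Let $m\in C_c^\infty$ and $n\in\{1,2\}$. Let $f$ be supported in the support of $a$, with $|\partial_x^jf|\lesssim M(Th)^{-j}$. Expanding $(fe^{-in\phi})(x-y)$ in $y$ under the kernel of $m(D)$ gives
$$m(D)(fe^{-in\phi})=e^{-in\phi}\Big(mf-im'f_x+\frac{in}2m''k_xf\Big)+R. \tag{7.1}$$
Here $m,m',m''$ are evaluated at $-nk$, and $\|R\|_\infty+T^{-1/2}\|R\|_2\lesssim M(Th)^{-2}$.

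**The amplitude equation.** Let $f=t^{-1/2}a$, $\Xi=fe^{-i\phi}$ and $\tilde\Gamma=(\Xi,g)$. By (6.2), $\tilde\Gamma\approx\Gamma$.

Since $\omega'(k)=-x/t$ and $\omega''(k)k_x=-1/t$, (7.1) gives
$$\big(\partial_t-i\omega(D)\tilde P_\ell\big)\Xi=e^{-i\phi}\Big(f_t+\frac xtf_x+\frac f{2t}\Big)+O_{L^2}(T^{-2}h^{-3}).$$
The bracket vanishes. Using the equation for $g$, and (7.1) once more, we get
$$t\,\partial_t\tilde\Gamma\approx t\,(\Xi,\mathcal Lg)\approx-\frac{it}2\,(k\Xi,u^2).$$
Write $u=U+z$. The term $U^2$ is negligible, since its spectrum stays away from $\pm\ell$. By (6.1), the term $z^2$ contributes $O(T^{-1/2+12\delta})$, and $\int a|z|\,dx\lesssim T^{6\delta}$.

In the term $2Uz$ we insert (6.5) for $U$. We may then replace $z$ by $u$, because $\int aU$ and $\int ae^{-2i\phi}U$ are negligible. The result is
$$t\,\partial_t\tilde\Gamma\approx-i\ell\,(\Gamma M_0+\bar\Gamma M_2),\qquad M_n=\int ae^{-in\phi}u\,dx. \tag{7.2}$$

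**The second harmonic.** Let $\Xi_2=t^{-1}ak^{-\beta}e^{-2i\phi}$. Pair (2.6) with $\tilde P_{2\ell}\Xi_2$, which differs negligibly from $\Xi_2$. By (5.9), the right side contributes $O(T^{-1/2+2\delta}h^{-1})$.

On the left, (7.1) lets us replace $\partial_x$ by $2ik$ and $\omega(D)$ by $\omega(2k)$, with error $O(T^{-1/2}h^{-2})$. Since $2kx+\beta t\,\omega(2k)=2\beta tk^\beta(2^\alpha-1)$, we find
$$2(2^\alpha-1)M_2\approx\int ak^{-\alpha}e^{-2i\phi}u^2\,dx\approx\ell^{-\alpha}\Gamma^2. \tag{7.3}$$
The last step uses (6.5).

**The mean flow for $\alpha<0$.** Up to a negligible error, $M_0=\int a\,u_{\le T^{-1/2}}\,dx$. By (4.1),
$$\Big|\int a\,u_{\le T^{-1/2}}\,dx\Big|\lesssim T\sum_{\nu\lesssim T^{-1/2}}E_\nu\lesssim T^{5\delta-|\alpha|/2}.$$
Hence $M_0\approx0$.

**The mean flow for $\alpha>0$.** Fix $t$, and now put $f(x)=a(t,x)$. The equation gives
$$M_0=(f,u_0)-\int_0^t\big(i\omega(D)f,u(\tau)\big)\,d\tau+\frac12\int_0^t\big(f_x,u(\tau)^2\big)\,d\tau.$$
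The first term is at most $\|f/x\|_2\|xu_0\|_2\approx0$. For $0\le\tau\le t$ we have
$$\|u(\tau)\|_{Y_T}\lesssim T^{3\delta},\qquad\|(|D|+1/T)^{1/2}\omega(D)f\|_2\lesssim T^{-\beta}h^{-3}.$$
So the second term is $O(T^{-\alpha+3\delta}h^{-3})\approx0$.

In the third term, the times $\tau\le t_0:=tT^{-s/2}$ contribute $O(T^{-s/2}h^{-2})\approx0$. For $t_0\le\tau\le t$, the weight $\tilde a(\tau,x)=\tau f(x)/x$ is slow at time $\tau$, and
$$\tilde a_\tau+\frac x\tau\tilde a_x=f_x.$$
Moreover $\|\tilde a(t_0)\|_\infty\lesssim T^{-s/2}h^{-1}\approx0$. Lemma 5 and (6.6) therefore give
$$M_0\approx\frac12\int\frac tx\,au^2\,dx\approx-\frac{|\Gamma|^2}{\beta\ell^\alpha}. \tag{7.4}$$

**Proof of part (b).** Inserting these values of $M_0$ and $M_2$ in (7.2), we obtain for both signs of $\alpha$
$$t\,\partial_t\tilde\Gamma\approx i\gamma_\alpha\ell^{1-\alpha}|\Gamma|^2\,\tilde\Gamma.$$
By (6.7), $|\Gamma(t,\ell)|^2$ converges at a polynomial rate to a limit $L(\ell)$. It follows that
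$$\exp\big(-i\gamma_\alpha\ell^{1-\alpha}L(\ell)\log t\big)\,\Gamma(t,\ell)$$
varies by $O(T^{-c})$ on $[T,2T]$. It therefore converges, locally uniformly in $\ell$, to a continuous function $V(\ell)$. We have $|V|^2=L$, and $|V|\lesssim\epsilon w$ by Proposition 6.

For each fixed $\lambda$, (6.8) now shows that $u_\lambda$ equals $\psi(k/\lambda)$ times the main term in (b), up to an error which is $o(t^{-1/2})$ in $L^\infty$ and $o(1)$ in $L^2$.

It remains to sum in $\lambda$. The main terms in (6.8) are $O(\epsilon t^{-1/2}w(\lambda))$ in $L^\infty$ and $O(\epsilon\lambda^{\alpha/2}w(\lambda))$ in $L^2$. The corresponding pieces of the main term in (b) obey the same bounds, and both bounds are summable in $\lambda$. By (4.3) and (5.9), the errors in (6.8) and the non-admissible frequencies contribute in total $o(t^{-1/2})$ in $L^\infty$ and $o(1)$ in $L^2$. Dominated convergence gives the asymptotic formula.

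Finally, $\gamma_\alpha>0$ for $\alpha<0$. For $0<\alpha<1$ we have $2(2^\alpha-1)<2\alpha<1+\alpha$, so $\gamma_\alpha<0$. This completes the proof of the theorem. ∎
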